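\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{them}{Theorem}[section]
\newtheorem*{mthem}{Main Theorem}
\newtheorem{pro}[them]{Proposition}
\newtheorem{cor}[them]{Corollary}
\newtheorem{lem}[them]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[them]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[them]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\eps}{\varepsilon}

\title{A comparison principle for concave transport on the real line and the scaling limit of optimal matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
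\maketitle

\begin{abstract}
We prove that optimal transport on the real line, for any strictly concave cost, obeys a comparison principle. When $F_\mu-F_\nu$ is continuous, the net mass carried over an interval is a non-decreasing function of it, is $1$-Lipschitz for the uniform norm, and is given by a max--min formula. As a consequence, every continuous function with compact support, however rough, is transported by exactly one cyclically monotone plan. Taking a Brownian bridge, we obtain the scaling limit of the optimal matching of random points for every exponent $p<1$. This includes the exponents $p\le 1/2$, for which the rescaled cost diverges. The nesting trees of these matchings converge to continuum random trees of dimension $2$ that are not homeomorphic to the Brownian tree. We also obtain a rate of convergence to Juillet's excursion coupling as $p\to1$, and tail asymptotics for minimal Poisson matchings.
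\end{abstract}

We begin with the transport problem in a form that leaves room for infinite mass and infinite cost. Throughout, $\ell:\,]0,\infty[\,\to\R$ is increasing and strictly concave. The cost is $c(x,y)=\ell(|y-x|)$, with $c(x,x)=\ell(0^+)\ge-\infty$. The main examples are $\ell_p(r)=r^p/p$ for $p<1$, $p\neq0$, and $\ell_0=\log$. We write $\|\cdot\|$ for the uniform norm, $\C$ for the space of continuous functions on $\R$ that vanish outside $[0,1]$, and $\omega_F$ for the modulus of continuity of $F$.

\begin{defi}\label{def:plan}
A \emph{route} is a point $(x,y)$ of $\Omega=\{(x,y)\in\R^2:x\ne y\}$. Its \emph{source} is $x$, its \emph{target} is $y$ and its \emph{length} is $|y-x|$. A \emph{plan} is a Borel measure $\pi$ on $\Omega$ whose restriction $\pi^r$ to the routes longer than $r$ is finite for every $r>0$. It is \emph{monotone} if
\[\sum_i c(x_i,y_i)\le\sum_i c(x_{i+1},y_i)\]
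for every finite family $(x_i,y_i)_{i\in\Z/N\Z}$ of routes of its support.

For a finite plan with marginals $\mu$ and $\nu$, let $F_\pi=F_\mu-F_\nu$ be the difference of their distribution functions. A plan $\pi$ \emph{transports} a function $F$ if $F_{\pi^r}\to F$ uniformly as $r\to0$. Its \emph{flux} is
\[\Phi_\pi(a,b)=\pi(x\le a,\ y>b)-\pi(y\le a,\ x>b),\qquad a<b.\]
Plans are said to converge when they converge vaguely on $\Omega$.
\end{defi}

If $\ell(0^+)$ is finite and $\mu,\nu$ have compact support, any optimal coupling of $\mu$ and $\nu$, deprived of its diagonal part, is a finite monotone plan that transports $F_\mu-F_\nu$. Here is what is known about these couplings.

\begin{itemize}
\item For strictly convex costs, which serve as a model, the solution is the quantile coupling. Its distribution function is $\min(F_\mu(a),F_\nu(b))$. It is therefore explicit, monotone in the data and stable for the Kolmogorov distance.
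\item For $\ell_p$ with $p\to1^-$, Juillet \cite{J} proved that the solutions converge to the \emph{excursion coupling}, which joins the two ends of each excursion of $F_\mu-F_\nu$. Kanoria \cite{K} recently extended this selection principle to $\R^d$.
\item For a fixed concave cost, the solution is unique when the marginals have no atoms \cite{GM,PPS}. Its routes, drawn as arches over the line, do not cross \cite{M}. Discrete problems split into independent layers, which are solved by recursive algorithms \cite{A+,DSS,BTWZ}. The solution depends on the cost in an intricate way \cite{Bu}.
\item For $n$ random sources and $n$ random targets on an interval, the order of the optimal cost changes at $p=1/2$ \cite{CDES,GT}. For $1/2<p<1$, Goldman and Trevisan \cite{GT} used Young integration to define the cost of transporting a Brownian bridge, and proved that the optimal \emph{cost} divided by $\sqrt n$ converges in law to it. For $p\le1/2$ and uniform points, the mean of this ratio diverges. Holroyd, Janson and W\"astlund \cite{HJW} studied the microscopic picture, that is, minimal matchings of Poisson processes. To our knowledge, the macroscopic limit of the optimal \emph{matching} has not been obtained for any $p<1$.
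\end{itemize}

We show that the three properties of the quantile coupling listed above have counterparts for every strictly concave cost. The estimates involve neither the cost nor the total mass, so they extend the transport problem to all of $\C$.

\begin{mthem}
Let $F\in\C$ and let $\pi$ be a plan. The following assertions are equivalent.
\begin{enumerate}
\item (Limit of optimal plans) There are finite monotone plans $\pi_n$ on $[0,1]^2$ such that $F_{\pi_n}\to F$ uniformly and $\pi_n\to\pi$.
\item (Monotonicity) $\pi$ is monotone and transports $F$.
\item (Max--min formula) $\pi$ is singular with respect to its image under $(x,y)\mapsto(y,x)$, and its flux is the function $\Phi_F$ defined by \eqref{eq:formula} below.
\end{enumerate}
Exactly one plan $\pi_F$ satisfies them. Moreover, if $\gamma$ is any monotone plan and $\gamma$ transports $G$, then
\begin{equation}\label{eq:main}
\inf(G-F)\le\Phi_\gamma-\Phi_F\le\sup(G-F).
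\end{equation}
\end{mthem}

When $\ell=\ell_p$ we add a superscript $p$ to $\pi_F$ and $\Phi_F$. Let $\Phi^\exc_F(a,b)$ be the point of $[\min_{[a,b]}F,\max_{[a,b]}F]$ closest to $0$. For $F=F_\mu-F_\nu$ this is the flux of the excursion coupling. The following corollary makes the convergence in \cite{J} quantitative.

\begin{cor}\label{cor:rate}
For $F\in\C$ and $0<p<1$ we have $\|\Phi^p_F-\Phi_F^\exc\|\le\omega_F(1-p)$.
\end{cor}

We turn to random points. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent, with a common atomless law $\mu$ on $[0,1]$. Let $\sigma$ minimize $\sum_ic(X_i,Y_{\sigma(i)})$ and put
\[\pi_n=\frac1{\sqrt{2n}}\sum_{i=1}^n\delta_{(X_i,Y_{\sigma(i)})}.\]
The $n$ arches cut the upper half-plane into $n+1$ regions. These are the vertices of the \emph{nesting tree} $T_n$, which has one edge across each arch. The height function $H_\pi$ and the tree $\T_F$ are defined in Section \ref{sec:def}. The letter $B$ denotes a standard Brownian bridge, extended by $0$ outside $[0,1]$.

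\begin{them}[Scaling limit]\label{thm:limit}
Let $F=B\circ F_\mu$. For each $n\ge2$ the points can be coupled with $B$ so that, with probability at least $1-C/n$ and for all costs $\ell$ simultaneously,
\[\|\Phi_{\pi_n}-\Phi_F\|\le \frac{C\log n}{\sqrt n},\]
where $C$ is universal. For every $\ell$, the plan $\pi_n$ converges in law to $\pi_F$.

If $F_\mu$ is H\"older continuous, the same holds for $\|H_{\pi_n}-H_{\pi_F}\|$ with the bound $C(\log n)^2/\sqrt n$, where $C$ now depends on $\mu$. In that case $T_n$, with edges of length $1/\sqrt{2n}$, converges in law to $\T_F$ for the Gromov--Hausdorff topology.
\end{them}

\begin{them}[The limit objects]\label{thm:geometry}
For $p<1$ let $\T^p$ be the tree $\T_B$ associated with $\ell_p$.
\begin{enumerate}
\item Almost surely $\T^p$ has Hausdorff dimension $2$.
\item Almost surely $\T^p$ has branch points other than the root, and none of them has odd degree. Hence it is not homeomorphic to Aldous's Brownian tree, whose branch points all have degree $3$.
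\item The laws of the plans $\pi^p_B$, $p<1$, are pairwise singular.
\item As $p\to1$, the height function of $\pi_B^p$ converges uniformly to $|B|$, almost surely.
\end{enumerate}
\end{them}

Finally, consider two independent Poisson processes of intensity $1$ on $\R$. For $p<1$ there is almost surely a unique perfect matching between them that is monotone for $\ell_p$. The length $X$ of its typical edge, under the Palm law $\P^*$, satisfies $\E^*X^{1/2}=\infty$ and $\P^*(X>t)=O(t^{-1/2})$ \cite[Theorems 1, 2 and 4]{HJW}.

\begin{them}\label{thm:poisson}
For every $p<1$ there is $\rho_p\in\,]0,\infty[$ such that $\P^*(X>t)\sim\rho_p\,t^{-1/2}$ as $t\to\infty$.
\end{them}

The paper is organized as follows. Section \ref{sec:def} defines $\Phi_F$ and $\T_F$. Section \ref{sec:arches} contains a priori estimates on monotone plans. The comparison principle is proved in Section \ref{sec:comparison}. It is inspired by the one of Sternberg, Williams and Ziemer for functions of least gradient \cite{SWZ}; see Remark \ref{rem:lg}. Section \ref{sec:final} completes the proofs of the Main Theorem and of its corollary, and Section \ref{sec:random} proves the three probabilistic theorems. Section \ref{sec:remarks} gathers further comments.

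\section{Definition of the flux function and of the tree}\label{sec:def}

A \emph{matching} is a finite sum of unit Dirac masses on $\Omega$. It is \emph{simple} if all the endpoints of its routes are distinct. A simple matching is monotone if and only if it is an optimal assignment of its sources to its targets.

Consider a set $E=[x_1,y_1]\cup\dots\cup[x_N,y_N]$ with $x_1<y_1<x_2<\dots<y_N$. For $a<b$, we write $E\in\mathcal E(a,b)$ if some optimal matching $M$ of the $x_i$ to the $y_i$ has $\Phi_M(a,b)=1$. This family depends on the cost, but not on $F$. We define
\begin{equation}\label{eq:formula}
\Phi_F(a,b)=\Big(\sup_{E\in\mathcal E(a,b)}\min_EF\Big)^+-\Big(\sup_{E\in\mathcal E(a,b)}\min_E(-F)\Big)^+.
\end{equation}
If $\mathcal E(a,b)$ is replaced by the single set $[a,b]$, the formula gives $\Phi_F^\exc$.

For $a\le b$, a route \emph{covers} $[a,b]$ if $\min(x,y)\le a$ and $\max(x,y)>b$. Let $m_\pi(a,b)$ be the mass of these routes. The flux $\Phi_\pi(a,b)$ is their mass counted with the sign of $y-x$. For a finite plan, $F_\pi(z)$ is the signed mass of the routes covering $z$. The \emph{height function} is $H_\pi(z)=m_\pi(z,z)$, and $d_\pi(a,b)$ is the mass of the routes that cover exactly one of the points $a,b$.

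Suppose that $F\in\C$ and $\sum_k\omega_F(3^{-k})<\infty$. We will see in Lemma \ref{lem:tree} that $H=H_{\pi_F}$ is continuous and that
\begin{equation}\label{eq:tree}
d_{\pi_F}(a,b)=H(a)+H(b)-2\min_{[a,b]}H.
\end{equation}
The quotient of $[0,1]$ by this pseudo-distance is the compact real tree coded by $H$ (see \cite{LG}). We denote it by $\T_F$ and root it at the class of $0$. The degree of a point is the number of connected components of its complement, and a branch point is a point of degree at least $3$.

\section{Monotone plans and their arches}\label{sec:arches}

For $z_1<z_2<z_3<z_4$, the monotonicity and the strict concavity of $\ell$ give
\begin{equation}\label{eq:four}
c(z_1,z_3)+c(z_2,z_4)>\max\{c(z_1,z_2)+c(z_3,z_4),\ c(z_1,z_4)+c(z_2,z_3)\}.
\end{equation}
In words, two crossing arches cost more than either of the two other pairings of their endpoints. The next lemma collects consequences of swapping two routes, in the spirit of \cite{M,J}. Its last item is the quasistability of \cite{HJW}.

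\begin{lem}[Swapping lemma]\label{lem:swap}
The support of a monotone plan has the following properties.
\begin{enumerate}
\item[(i)] Its arches do not cross: the open intervals spanned by two routes are disjoint or nested.
\item[(ii)] No point is both a source and a target.
\item[(iii)] If two nested routes have opposite orientations, the outer one extends on each side of the inner one by more than the length of the inner one.
\item[(iv)] If $\ell=\ell_p$, there is $\kappa=\kappa(p)\ge1$ such that any two routes $(x,y)$ and $(x',y')$ satisfy $\min(|y-x|,|y'-x'|)\le\kappa|x'-y|$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (i) follows from \eqref{eq:four}. Consider two routes $(x,y)$ and $(x',y')$ of lengths $L\le L'$ in some order, and put $\delta=|x'-y|$. Swapping them gives
\[\ell(L)+\ell(L')\le\ell(\delta)+\ell(L+L'+\delta).\]
For $\delta=0$ this contradicts strict concavity, which proves (ii). By concavity the inequality implies $2\ell(L)\le\ell(\delta)+\ell(2L+\delta)$. For $\ell_p$ this reads $2\ell_p(1)\le\ell_p(\delta/L)+\ell_p(2+\delta/L)$, which fails when $\delta/L$ is small. This proves (iv).

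In (iii), let $\beta$ be the inner length and $\alpha,\alpha'$ the two margins, which are positive by (ii). Swapping gives
\begin{equation}\label{eq:margin}
\ell(\alpha+\beta+\alpha')+\ell(\beta)\le\ell(\alpha)+\ell(\alpha').
\end{equation}
Since $\ell$ is strictly increasing, $\beta<\alpha$ and $\beta<\alpha'$.
\end{proof}

\paragraph{Matchings in the disc}
Let $D$ be the open unit disc and $O$ a point of its boundary. We identify $\R$ with $\partial D\setminus\{O\}$, run counterclockwise. A route $(x,y)$ becomes a straight chord directed from $x$ to $y$. Its \emph{cap} is the side of this chord that does not contain $O$. For a monotone matching $M$ and a point $\zeta\in D$ on none of its chords, put
\[U_M(\zeta)=\sum_{(x,y)\in M}\operatorname{sgn}(y-x)\,\one\{\zeta\text{ lies in the cap of }(x,y)\},\]
where routes are counted with multiplicity. This function has two properties.
\begin{enumerate}
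\item[(U1)] It increases strictly when a chord is crossed from its left to its right.
\item[(U2)] It vanishes near $O$. Near a point $z\in\R$, all its values lie between $F_M(z^-)$ and $F_M(z)$.
\end{enumerate}
For (U1), note that by Lemma \ref{lem:swap}(ii) a chord is used in one direction only. For (U2), note that $U_M=F_M(z)$ near a point $z$ that is not an endpoint. At an endpoint, the chords all leave $z$ or all arrive at $z$. By (U1), $U_M$ then varies monotonically as one turns around $z$.

\paragraph{From matchings to plans}
Let $\pi$ be a finite monotone plan of mass $m>0$, and let $M_N$ consist of $\lfloor Nm\rfloor$ independent routes of law $\pi/m$. Almost surely $M_N$ is monotone and $F_{M_N}/N\to F_\pi$ uniformly, by the Glivenko--Cantelli theorem. For fixed $a,b,r,z$, we also have $\Phi_{M_N}(a,b)/N\to\Phi_\pi(a,b)$ and $F_{M_N^r}(z)/N\to F_{\pi^r}(z)$. If $\pi$ is infinite, we apply this to $\pi^s$ and let $s\to0$, noting that $\Phi_{\pi^s}(a,b)=\Phi_\pi(a,b)$ for $s\le b-a$. We call these two steps \emph{sampling}. They reduce Lemma \ref{lem:apriori}(a) and Theorem \ref{thm:comparison} to the case of matchings.

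\begin{lem}\label{lem:apriori}
Let $\pi$ be a monotone plan that transports $F$. Write $\langle F\rangle_I=[\inf_IF,\sup_IF]$.
\begin{enumerate}
\item[(a)] We have $F_{\pi^r}(z)\in\langle F\rangle_{[z-r,z]}\cap\langle F\rangle_{[z,z+r]}$ and $\Phi_\pi(a,b)\in\langle F\rangle_{[a,b]}$.
\item[(b)] For all $z\in\R$ and $r>0$,
\begin{align*}
m_\pi(z-r,z+r)&-m_\pi(z-3r,z+3r)\\
&=|\Phi_\pi(z-r,z+r)-\Phi_\pi(z-3r,z+3r)|\le\osc_{[z-3r,z+3r]}F.
\end{align*}
\end{enumerate}
\end{lem}
\begin{proof}
(a) By sampling, assume that $\pi=M$ is a matching. Let $[u,v]$ be spanned by one of its routes, and let $s$ be the signed number of routes whose interval strictly contains $[u,v]$. No chord crosses the chord of $[u,v]$, so $U_M$ equals $s$ all along it, on the side of $O$. By (U2), $s$ lies between $F(u^-)$ and $F(u)$, and also between $F(v^-)$ and $F(v)$.

The routes covering $z$ are nested. If they are all longer than $r$, then $F_{M^r}(z)=F(z)$. Otherwise choose for $[u,v]$ the longest one of length at most $r$. Then $F_{M^r}(z)=s$, with $u\in\,]z-r,z]$ and $v\in\,]z,z+r]$. Similarly, if every route covering $a$ covers $[a,b]$, then $\Phi_M(a,b)=F(a)$. Otherwise choose the longest route that covers $a$ but not $[a,b]$. Then $\Phi_M(a,b)=s$, with $v\in\,]a,b]$.

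(b) The routes covering $[z-r,z+r]$ are nested and longer than $2r$. If two of them have opposite orientations, the outer one covers $[z-3r,z+3r]$ by Lemma \ref{lem:swap}(iii). Hence those that do not cover $[z-3r,z+3r]$ have a common orientation. This gives the equality, and (a) gives the inequality.
\end{proof}

\section{The comparison principle}\label{sec:comparison}

In this section the data may have atoms and unbounded support. For a c\`adl\`ag function $G$, put $\overline G(z)=\max(G(z^-),G(z))$ and $\underline G(z)=\min(G(z^-),G(z))$.

\begin{them}\label{thm:comparison}
Let $\pi$ and $\pi'$ be monotone plans, for the same cost, that transport $G$ and $G'$. Then for all $a<b$,
\[\Phi_\pi(a,b)-\Phi_{\pi'}(a,b)\le\sup_{z\in\R}\big(\overline G(z)-\underline{G'}(z)\big).\]
\end{them}

By sampling, it is enough to treat two monotone matchings $M$ and $M'$. We denote the right-hand side by $\delta$. It is non-negative, since $F_M$ and $F_{M'}$ vanish near infinity. The chords of $M$ and $M'$ cut $D$ into finitely many convex cells, on which $U_M$ and $U_{M'}$ are constant. The first lemma is the heart of the paper.

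\begin{lem}[Maximum principle]\label{lem:max}
On every cell, $U_M-U_{M'}\le\delta$.
\end{lem}
\begin{proof}
Let $P$ be a cell on which $U_M-U_{M'}$ is maximal, and suppose that this maximum exceeds $\delta$. By (U2), the closure of $P$ does not meet $\partial D$. So $P$ is a convex polygon with vertices in $D$. The chords that carry two consecutive sides cross each other, whereas two chords of the same matching never do. Hence each side belongs to exactly one of the two matchings, and $M$ and $M'$ alternate.

Let $g_j$, $j\in\Z/2k\Z$, be the chords that carry the successive sides, in counterclockwise order. Here $k\ge2$, and we take $j$ odd for $M$. Direct $g_j$ so that $P$ lies on its left, and call $s_j$ its first endpoint and $t_j$ its last. Leaving $P$ cannot increase $U_M-U_{M'}$. By (U1), it follows that $(t_j,s_j)$ is a route of $M$ for $j$ odd, and that $(s_j,t_j)$ is a route of $M'$ for $j$ even. We apply the monotonicity of $M$ to the first family and that of $M'$ to the second, and add:
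\begin{equation}\label{eq:cycle}
\sum_jc(s_j,t_j)\le\sum_jc(t_{j-1},s_{j+1}).
\end{equation}

We claim that the chord $[t_{j-1},t_j]$ crosses $g_{j+1}$ inside $D$. Since the boundary of $P$ turns left at each vertex, $t_j$ lies strictly to the right of $g_{j+1}$, and $t_{j+1}$ lies strictly to the left of $g_j$. The chord $g_{j-1}$ carries a side of $P$ and does not cross $g_{j+1}$. So $t_{j-1}$ either lies strictly to the left of $g_{j+1}$ or is one of its endpoints. It is not $s_{j+1}$, because one of these two points is a source and the other a target of the same matching. It is not $t_{j+1}$, because $t_{j-1}$ lies strictly to the right of $g_j$. The claim follows.

Inequality \eqref{eq:four} now gives
\[c(t_{j-1},t_j)+c(s_{j+1},t_{j+1})>c(t_{j-1},s_{j+1})+c(t_j,t_{j+1}),\]
where all four terms are finite. When we sum over $j$, the terms $c(t_{j-1},t_j)$ cancel the terms $c(t_j,t_{j+1})$. What remains contradicts \eqref{eq:cycle}.
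\end{proof}

\begin{lem}\label{lem:centre}
If $a<b$ are not endpoints of $M$ or $M'$, there is a cell on which both $U_M=\Phi_M(a,b)$ and $U_{M'}=\Phi_{M'}(a,b)$.
\end{lem}
\begin{proof}
Call \emph{major} the side of a chord that contains at least two of the three points $a,b,O$, and \emph{minor} the other side. Let $C_M$ be the intersection of the open major sides of the chords of $M$. It is open and convex. The major side is the cap exactly when the route covers $[a,b]$, so $U_M=\Phi_M(a,b)$ on $C_M$.

We check that $C_M$ meets the interior of each edge of the triangle $\Delta$ with vertices $a,b,O$. A closed minor side that meets an edge contains exactly one of its two ends. Two minor sides that contain different ends are not nested, and both miss the third vertex. As their chords do not cross, their closures are disjoint in $D$. By connectedness, the closed minor sides cannot cover the edge.

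Thus $C_M$ contains a triangle with one vertex inside each edge of $\Delta$. The complement of this triangle in $\Delta$ consists of three corners, and each corner misses one edge of $\Delta$. The convex set $C_{M'}\cap\Delta$ meets all three edges, so it is not contained in a corner. Hence the open set $C_M\cap C_{M'}$ is not empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
The two lemmas give $\Phi_M(a,b)-\Phi_{M'}(a,b)\le\delta$ when $a$ and $b$ are not endpoints. The general case follows because fluxes are right-continuous in $a$ and $b$.
\end{proof}

\section{Proof of the Main Theorem and of its corollary}\label{sec:final}

\begin{pro}\label{pro:exist}
Every $F\in\C$ is transported by a unique monotone plan $\pi_F$. It is concentrated on $[0,1]^2$ and its marginals have no atoms. If $\pi_n$ are monotone plans on $[0,1]^2$ that transport $F_n$, and $F_n\to F$ uniformly, then $\pi_n\to\pi_F$.
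\end{pro}
\begin{proof}
\emph{Uniqueness.} By Theorem \ref{thm:comparison}, two monotone plans that transport $F$ have the same flux. Let $\check\pi$ be the image of $\pi$ under $(x,y)\mapsto(y,x)$. The flux is the distribution function of $\pi-\check\pi$ on $\{x<y\}$, so it determines $\pi-\check\pi$. By Lemma \ref{lem:swap}(ii) the measures $\pi$ and $\check\pi$ are mutually singular. Hence $\pi$ is the positive part of $\pi-\check\pi$.

\emph{Convergence.} Let $\pi_n$ be as in the statement. Since $m_{\pi_n}(z-1,z+1)=0$, Lemma \ref{lem:apriori}(b) gives $m_{\pi_n}(z-3^{-k},z+3^{-k})\le2k\|F_n\|$. Given $r>0$, every route of $[0,1]^2$ longer than $r$ covers one of finitely many fixed intervals of this form. So the masses of the $\pi_n^r$ are bounded, and every subsequence has a further subsequence converging to a plan $\pi$. Each route in the support of $\pi$ is a limit of routes in the supports of the $\pi_n$. Hence $\pi$ is monotone.

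By Lemma \ref{lem:apriori}(a), $\|F_{\pi_n^r}-F\|\le\omega_F(r)+\|F_n-F\|$. If $\pi$ does not charge the routes of length $r$, then along the subsequence $F_{\pi_n^r}(z)\to F_{\pi^r}(z)$ for all but countably many $z$. By right-continuity in $z$, and then in $r$, we obtain
\begin{equation}\label{eq:trunc}
\|F_{\pi^r}-F\|\le\omega_F(r)\qquad\text{for all }r>0.
\end{equation}
Thus $\pi$ transports $F$. By uniqueness, the whole sequence converges.

\emph{Existence.} By rounding piecewise affine approximations of $nF$, we find integer-valued c\`adl\`ag step functions $W_n$ that vanish outside $]0,1[$, have jumps $\pm1$ and satisfy $W_n/n\to F$ uniformly. Let $M_n$ be an optimal matching of the upward jumps of $W_n$ to its downward jumps. Then $M_n$ is simple and monotone, $F_{M_n}=W_n$, and the previous step applies to $M_n/n$.

\emph{Atoms.} By Lemma \ref{lem:swap}(ii), the modulus of the jump of $F_{\pi^r}$ at $z$ is the $\pi^r$-mass of the routes with an endpoint at $z$. This mass increases as $r\downarrow0$, while the jump tends to $0$. So the mass is zero.
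\end{proof}

\paragraph{Layers}
We recall the classical decomposition into layers \cite{A+,DSS,HJW}. Let $M$ be a simple monotone matching and $W=F_M$. If a route spans $[u,v]$, the points of $]u,v[$ are matched among themselves. Hence the jumps of $W$ at $u$ and at $v$ take place between the same two integers $k-1$ and $k$. We call $k$ the \emph{level} of the route. For $k\ge1$, the routes of level $k$ form a monotone matching $M[k]$, with $F_{M[k]}=\one_{\{W\ge k\}}$.

List the routes that cover $[a,b]$ from the outermost to the innermost. The partial sums of their signs form a walk from $0$ to $\Phi_M(a,b)$, in which the route spanning $[u,v]$ makes the step from $W(u^-)$ to $W(u)$. Counting the steps between $k-1$ and $k$, we find
\begin{equation}\label{eq:layer}
\Phi_{M[k]}(a,b)=\one\{\Phi_M(a,b)\ge k\},\qquad k\ge1.
\end{equation}

\begin{proof}[Proof of the Main Theorem]
Proposition \ref{pro:exist} and its proof show that assertions 1 and 2 both mean $\pi=\pi_F$. Write $\Phi=\Phi_{\pi_F}$. Since $F$ is continuous, Theorem \ref{thm:comparison} gives \eqref{eq:main} with $\Phi$ in place of $\Phi_F$. In particular $\Phi_{M_n}/n\to\Phi$, where $M_n$ are the matchings constructed above. The uniqueness argument shows that at most one plan satisfies assertion 3. So it remains to prove $\Phi=\Phi_F$. Fix $a<b$ and $h>0$, and let $k=\lceil nh\rceil$.

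Suppose that $E\in\mathcal E(a,b)$, with associated matching $M$, and that $\min_EF>h$. For large $n$ we have $W_n\ge k$ on a neighbourhood of $E$. Theorem \ref{thm:comparison} then gives $\Phi_{M_n[k]}(a,b)\ge\Phi_M(a,b)=1$. By \eqref{eq:layer}, $\Phi_{M_n}(a,b)\ge k$, and so $\Phi(a,b)\ge h$.

Suppose conversely that $\Phi(a,b)>h$. For large $n$, \eqref{eq:layer} gives $\Phi_{M_n[k]}(a,b)=1$. The closure $E$ of $\{W_n\ge k\}$ therefore belongs to $\mathcal E(a,b)$, and $\min_EF\ge h-\|W_n/n-F\|$.

We have proved that $\Phi^+$ is the first term of \eqref{eq:formula}. Reversing all routes changes $F$ into $-F$ and $\Phi$ into $-\Phi$. Hence $\Phi^-$ is the second term.
\end{proof}

By a change of variable in $\ell$, all of this holds on any compact interval in place of $[0,1]$. We now describe the height function. Put $r_k=3^{-k}$ and $\Psi_k^\pi(z)=\Phi_\pi(z-r_k,z+r_k)$. For every monotone plan on $[0,1]^2$ that transports a function, Lemma \ref{lem:apriori}(b) gives
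\begin{equation}\label{eq:partial}
m_\pi(z-r_K,z+r_K)=\sum_{k=0}^{K-1}|\Psi^\pi_{k+1}(z)-\Psi^\pi_k(z)|.
\end{equation}

\begin{lem}\label{lem:tree}
Let $F\in\C$ and $\pi=\pi_F$.
\begin{enumerate}
\item[(a)] We have $m_\pi(a,b)=\min_{[a,b]}H_\pi$. The same holds for each $\pi^r$.
\item[(b)] We have $H_\pi=\sum_{k\ge0}|\Psi^\pi_{k+1}-\Psi^\pi_k|$, and the $k$-th term is at most $\omega_F(2r_k)$.
\item[(c)] If $|b-a|\le r_K$, then $|F(b)-F(a)|\le d_\pi(a,b)\le2\sum_{k\ge K}\omega_F(2r_k)$.
\end{enumerate}
In particular, if $\sum_k\omega_F(r_k)<\infty$, then $H_\pi$ is continuous and \eqref{eq:tree} holds.
\end{lem}
\begin{proof}
The marginals have no atoms, so we may ignore the routes that have a given endpoint.

(a) Clearly $m_\pi(a,b)\le H_\pi$ on $[a,b]$. Consider the open intervals spanned by routes of the support that do not contain $[a,b]$. Any two of them are disjoint or nested. If they covered $[a,b]$, a finite subfamily would, and then a single one would. So some $z\in[a,b]$ lies in none of them, and $H_\pi(z)=m_\pi(a,b)$.

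(b) Let $K\to\infty$ in \eqref{eq:partial}, and use the inequality in Lemma \ref{lem:apriori}(b).

(c) We have $|F_{\pi^r}(b)-F_{\pi^r}(a)|\le d_\pi(a,b)$ for every $r$, which gives the lower bound. A route that covers $a$ but not $b$ does not cover $[a-r_K,a+r_K]$. By (b) and \eqref{eq:partial}, these routes have mass at most $\sum_{k\ge K}\omega_F(2r_k)$. The same holds with $a$ and $b$ exchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Let $\pi=\pi_F^p$ and $r=1-p$. In \eqref{eq:margin}, put $L=\alpha+\beta+\alpha'\le1$. We obtain $L^p+\beta^p\le2^{1-p}L^p$, hence
\[\beta\le\beta^p\le2^{1-p}-1\le r.\]
So nested routes of $\pi^r$ have the same orientation, and $H_{\pi^r}=|F_{\pi^r}|$. By Lemma \ref{lem:tree}(a), the flux of $\pi^r$ is $\Phi_G^\exc$ with $G=F_{\pi^r}$. If $b-a\ge r$, we deduce from \eqref{eq:trunc} that
\[|\Phi_\pi(a,b)-\Phi_F^\exc(a,b)|=|\Phi_G^\exc(a,b)-\Phi_F^\exc(a,b)|\le\|G-F\|\le\omega_F(r).\]
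If $b-a<r$, both $\Phi_\pi(a,b)$ and $\Phi_F^\exc(a,b)$ lie in $\langle F\rangle_{[a,b]}$, whose length is at most $\omega_F(r)$.
\end{proof}

\section{Random matchings and the Brownian plans}\label{sec:random}

\subsection{The scaling limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We use the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}. It couples the empirical process $\alpha_n$ of $n$ independent uniform variables with a Brownian bridge $B'$ so that, for all $s\ge0$,
\[\P\big(\sqrt n\,\|\alpha_n-B'\|>C\log n+s\big)\le Ce^{-s/C}.\]
We apply it independently to the two samples, with bridges $B'$ and $B''$, and put $B=(B'-B'')/\sqrt2$. With probability at least $1-C/n$,
\[\|F_{\pi_n}-F\|\le\eps_n:=C\log n/\sqrt n.\]
The function $F_{\pi_n}$ does not depend on $\ell$ or on $\sigma$. The flux estimate therefore follows from \eqref{eq:main}. By gluing the couplings, we may take $B$ independent of $n$. Then $F_{\pi_n}\to F$ in probability, and Proposition \ref{pro:exist}, applied along almost surely convergent subsequences, gives $\pi_n\to\pi_F$ in probability.

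Suppose now that $F_\mu$ is $\theta$-H\"older. Choose $K=O(\log n)$ with $r_K^\theta\le n^{-4}$. With probability at least $1-C/n$, the following two facts also hold. First, no two sample points are within distance $2r_K$ of each other, by a union bound. Second, the $1/3$-H\"older constant of $B$ is at most $\sqrt n$, since it has a finite second moment.

By the first fact, $H_{\pi_n}(z)$ differs from $m_{\pi_n}(z-r_K,z+r_K)$ by at most $1/\sqrt{2n}$. By the second fact and Lemma \ref{lem:tree}(b), the corresponding difference for $\pi_F$ is at most $C\sqrt n\,r_K^{\theta/3}\le C/\sqrt n$. Formula \eqref{eq:partial} then gives
\[\|H_{\pi_n}-H_{\pi_F}\|\le2K\eps_n+C/\sqrt n.\]

Finally, $\sqrt{2n}\,H_{\pi_n}$ is a contour function of $T_n$. The rescaled graph distance between the regions adjacent to $a$ and to $b$ is thus given by the right-hand side of \eqref{eq:tree}, with $H=H_{\pi_n}$. Hence the Gromov--Hausdorff distance between the rescaled vertex set of $T_n$ and $\T_F$ is at most $2\|H_{\pi_n}-H_{\pi_F}\|$.
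\end{proof}

\subsection{Localization for power costs}

From now on $\ell=\ell_p$, and $A=2\kappa+2$ with $\kappa$ as in Lemma \ref{lem:swap}(iv). Monotonicity is invariant under translations and dilations. The \emph{flanks} of an interval $J=[z-b,z+b]$ are the set $\{w:b\le|w-z|\le Ab\}$. By Lemma \ref{lem:swap}(iv),
\begin{equation}\label{eq:quasi}
\text{routes of length at least $(A-1)b$ cannot have both a source and a target in $J$.}
\end{equation}
This applies to any two such routes, or to a single one, in the support of a monotone plan. Item (b) below adapts an argument of \cite{HJW}.

\begin{lem}\label{lem:local}
Let $J=[z-b,z+b]$.
\begin{enumerate}
\item[(a)] If $F\in\C$ and $F\le h$ on the flanks of $J$, then $d_{\pi_F}(z,w)\ge F(z)-h$ whenever $|w-z|>Ab$.
\item[(b)] Let $M$ be a monotone set of routes whose endpoints are distinct and locally finite. Let $W$ be an integer-valued c\`adl\`ag step function that jumps by $+1$ at the sources and by $-1$ at the targets, and define levels as before. If $W\ge k$ on the flanks of $J$, then the routes of level at most $k$ with an endpoint in $J$ have both endpoints in $J$. They form a matching that transports $\min(W-k,0)\one_J$.
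\item[(c)] If $F\in\C$, $J\subset[0,1]$ and $F>h$ on the flanks of $J$, then $\pi_G\le\pi_F$ for $G=\min(F-h,0)\one_J$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\pi=\pi_F$ and $r=(A-1)b$. By \eqref{eq:quasi}, $F_{\pi^r}$ is monotone on $J$. By Lemma \ref{lem:apriori}(a), it is at most $h$ at both ends of $J$. Hence $F_{\pi^r}(z)\le h$. The routes of length at most $r$ that cover $z$ therefore have mass at least $F(z)-F_{\pi^r}(z)\ge F(z)-h$. None of them covers $w$.

(b) Fix $j\le k$. Since $W\ge k$ on both sides of $J$, the interval $J$ contains as many sources as targets of level $j$. If one of them were matched outside $J$, then a source and a target would both be. There is no jump of level $j$ in the interior of the flanks, so these two routes would have length at least $(A-1)b$. This contradicts \eqref{eq:quasi}. The last assertion holds because the jumps of $\min(W-k,0)$ are the jumps of $W$ of level at most $k$.

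(c) Apply (b) to the matchings $M_n$ of Proposition \ref{pro:exist}, with $k=\lceil nh\rceil$, and pass to the limit by that proposition.
\end{proof}

We will also use a standard fact about a two-sided Brownian motion $\beta$. The sequence $\beta_k=2^{k/2}\beta(2^{-k}\,\cdot)$, $k\in\Z$, is stationary and ergodic. So if an event concerning the path on a compact interval has positive probability, then almost surely $\beta_k$ realizes it for a set of indices of positive asymptotic density, both as $k\to+\infty$ and as $k\to-\infty$. By local absolute continuity, the same is true as $k\to+\infty$ for
\[B_{z,k}(t)=2^{k/2}\big(B(z+2^{-k}t)-B(z)\big),\]
for each fixed $z\in\,]0,1[$.

\subsection{Geometry of the limit}

\begin{proof}[Proof of Theorem \ref{thm:geometry}]
Write $\pi=\pi_B^p$, $H=H_\pi$, $m=m_\pi$ and $d=d_\pi$.

\emph{Dimension.} By Lemma \ref{lem:tree}(c), the projection $[0,1]\to\T^p$ is H\"older continuous of every exponent smaller than $1/2$. So the dimension is at most $2$.

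Let $\lambda$ be the image of Lebesgue measure under this projection. By the ergodic fact and Fubini's theorem, almost surely and for almost every $z$, we have $B_{z,k}\le-1$ on $\{1\le|t|\le A\}$ for a set of indices $k_1<k_2<\cdots$ of positive density. In particular $k_{j+1}/k_j\to1$. By Lemma \ref{lem:local}(a), the open ball of radius $2^{-k_j/2}$ around the class of $z$ has $\lambda$-measure at most $2A\,2^{-k_j}$. Hence the lower local dimension of $\lambda$ is at least $2$ almost everywhere. The mass distribution principle gives the lower bound.

\emph{Branch points.} A compact real tree without branch points outside its root is a countable union of segments, and has dimension at most $1$. So $\T^p$ has such branch points. Let $Z\subset\,]0,1[$ be the class of one of them, and let $h>0$ be the value of $H$ on $Z$. By Lemma \ref{lem:tree}(c), $B$ is constant on $Z$. So the closed set $Z$ contains no interval.

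The components of the complement of the branch point correspond to the bounded gaps of $Z$, on which $H>h$, together with one component containing the root. If the degree is a finite number $N\ge3$, we thus have $Z=\{z_1<\dots<z_N\}$. Put $z_{N+1}=z_1$. We claim that for every $i\le N$, the support of $\pi$ contains $(z_i,z_{i+1})$ or $(z_{i+1},z_i)$.

Let $i<N$ and $z_i<a<b<z_{i+1}$. By Lemma \ref{lem:tree}(a), $m(a,b)>h=m(z_i,z_{i+1})$. Since $d(z_i,z_{i+1})=0$, a positive mass of routes has one endpoint in $[z_i,a]$ and the other in $[b,z_{i+1}]$. Let $a\downarrow z_i$ and $b\uparrow z_{i+1}$, and recall that the support is closed in $\Omega$.

For $i=N$, let $a<z_1$ and $b>z_N$. We have $\min_{[a,z_1]}H<h$, since otherwise $Z$ would contain a point to the left of $z_1$. So some route of the support covers $[z_1,z_N]$ and has its left endpoint in $]a,z_1]$. Likewise, some route covers $[z_1,z_N]$ and has its right endpoint in $]z_N,b]$. These two routes are nested, and the inner one has both properties. Letting $a\uparrow z_1$ and $b\downarrow z_N$ proves the claim.

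By Lemma \ref{lem:swap}(ii), sources and targets alternate around the cycle $z_1,\dots,z_N$. So $N$ is even. For the degrees in the Brownian tree of \cite{Al}, see \cite{DLG}.

\emph{Singularity.} Let $p<q<1$. Consider four points with successive gaps $1,s,1$. For $\ell_p$, the nested pairing is cheaper than the side-by-side pairing exactly when the power mean of order $p$ of $s$ and $2+s$ is smaller than $1$. Power means increase strictly with their order. The mean of order $q$ is smaller than $1$ for small $s$, and larger than $1$ for $s=1$. So we can choose $s$ such that $\ell_p$ strictly prefers the nested pairing and $\ell_q$ strictly prefers the other one.

Rescale these four points into $]-1,1[$, symmetrically about $0$, and let $E$ be the union of the two outer gaps. Let $f$ be the continuous function equal to $-1$ on $E$, equal to $0$ outside the $\eta$-neighbourhood of $E$, and affine in between. Then $\pi_f^p$ is an optimal coupling that moves a unit mass from each of two intervals of length $\eta$ to two others. For small $\eta$ it must follow the nested pairing. Its support then contains two routes that strictly violate monotonicity for $\ell_q$. By Proposition \ref{pro:exist}, there is $\eps>0$ such that $\pi_G^p$ is not $\ell_q$-monotone whenever $G$ is continuous, vanishes outside $[-1,1]$ and satisfies $\|G-f\|\le\eps$.

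Almost surely, there are infinitely many $k$ for which $|B_{1/2,k}-f|<\eps/2$ on $[-A,A]$. For such a $k$ large enough, we apply Lemma \ref{lem:local}(c) in the rescaled coordinates, with $J=[-1,1]$ and $h=-\eps/2$. The resulting function $G$ is within $\eps$ of $f$, so $\pi_B^p$ dominates a rescaled copy of a plan that is not $\ell_q$-monotone. Thus the closed set of $\ell_q$-monotone plans has probability $0$ for the law of $\pi_B^p$, and probability $1$ for the law of $\pi_B^q$.

\emph{The limit $p\to1$.} By Corollary \ref{cor:rate}, each $\Psi_k^\pi$ converges uniformly to $\Psi_k^\exc(z)=\Phi_B^\exc(z-r_k,z+r_k)$. The series of Lemma \ref{lem:tree}(b) is dominated independently of $p$. The sequence $\Psi^\exc_k(z)$ is monotone in $k$, starts at $0$ and tends to $B(z)$. So the limit of the series is $|B(z)|$.
\end{proof}

\subsection{The Poisson matching}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
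Let $W$ be the two-sided walk with $W(0)=0$ that jumps by $+1$ at the sources and by $-1$ at the targets. For $r\in\,]0,1[$, let $N_t(r)$ be the number of routes longer than $rt$ with source in $[0,t]$. By definition of the Palm law,
\[\E N_t(r)=t\,\P^*(X>rt).\]

\emph{Uniform integrability.} This step follows \cite{HJW}. Cut $[0,t]$ into a bounded number of intervals shorter than $rt/\kappa$. In each of them, the endpoints of the routes longer than $rt$ are all sources or all targets. Let $u$ and $v$ be the first and the last of these endpoints. Since arches do not cross, the other endpoints in $[u,v]$ are matched among themselves. So the long routes have exactly $|W(v)-W(u^-)|$ endpoints there. Hence $N_t(r)\le C\osc_{[0,t]}W$, where $C$ depends only on $p$ and $r$. By Doob's inequality, $N_t(r)/\sqrt t$ is bounded in $L^2$.

\emph{Convergence in law.} The process $W(t\,\cdot)/\sqrt t$ converges in law, locally uniformly, to $V=\sqrt2\,\beta$. Along any sequence $t\to\infty$, we may assume that the convergence is almost sure. By the ergodic fact, there are almost surely an integer $b\ge2$ and a rational $h$ such that $V<h$ on $[-1,2]$ and $V>h$ on the flanks of $J=[-b,b]$. We take the first such pair in a fixed enumeration and put $G=\min(V-h,0)\one_J$.

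For large $t$, Lemma \ref{lem:local}(b) applies to the interval $tJ$ with $k=\lceil h\sqrt t\rceil$. The matching it provides contains all the routes with an endpoint in $[0,t]$. Dilate this matching by $1/t$ and give each route the mass $1/\sqrt t$. By Proposition \ref{pro:exist}, it then converges to $\pi_G$. For all but countably many $r$, the plan $\pi_G$ almost surely does not charge the routes of length $r$. We fix such an $r$. As the marginals of $\pi_G$ have no atoms,
\[N_t(r)/\sqrt t\longrightarrow\Lambda:=\pi_G(0\le x\le1,\ |y-x|>r).\]

Consequently $\sqrt t\,\P^*(X>rt)\to\E\Lambda<\infty$, and we set $\rho_p=\sqrt r\,\E\Lambda$. Finally, Lemma \ref{lem:apriori}(a) gives
\[\Lambda\ge F_{\pi_G^r}(1)-F_{\pi_G^r}(0)\ge\min_{[1,2]}V-\max_{[-1,0]}V.\]
The right-hand side is positive with positive probability, so $\rho_p>0$.
\end{proof}

\section{Bibliographic remarks and perspectives}\label{sec:remarks}

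\begin{rem}[Functions of least gradient]\label{rem:lg}
In a strictly convex planar domain, Euclidean transport from the boundary to the boundary is equivalent to the least gradient problem \cite{GRS,DS}. For continuous boundary data, that problem has a unique solution and a comparison principle \cite{SWZ}. Our function $U_M$ plays the role of that solution, and this analogy suggested Lemma \ref{lem:max}. Here no metric on the disc and no finite energy are assumed, and the proof uses only \eqref{eq:four} and Lemma \ref{lem:swap}(ii). Formula \eqref{eq:formula} has the form of Matheron's representation of increasing operators in mathematical morphology \cite{Ma}. Associating a tree with the excursion coupling was proposed in the last remark of \cite{J}.
\end{rem}

\begin{rem}[Atoms]
The envelopes in Theorem \ref{thm:comparison} are necessary. In the example $\mu=\frac12(\delta_0+\delta_5)$, $\nu=\frac12(\delta_4+\delta_9)$, $p=1/2$ of \cite{J}, all couplings are optimal. The fluxes over $[3,6]$ of the two extreme couplings differ by $1/2$, which is exactly the bound given by the theorem.
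\end{rem}

\begin{rem}[Other random data]
Let $\mu$ and $\nu$ be any atomless probability measures on $[0,1]$. By \eqref{eq:main} and the Dvoretzky--Kiefer--Wolfowitz inequality, the flux of the optimal coupling of two $n$-samples is within $C/\sqrt n$ of $\Phi_{F_\mu-F_\nu}$, uniformly and in expectation. The constant is universal. More generally, Proposition \ref{pro:exist} turns any functional limit theorem for the counting function, with a limit in $\C$, into a scaling limit for the optimal matching.
\end{rem}

\begin{rem}[The greedy matching]
For finitely many points with distinct mutual distances, the greedy, or stable, matching \cite{HJW,OS} is the optimal one for $\ell_p$ as soon as $p$ is negative enough. Approximating $F\in\C$ by such configurations and using \eqref{eq:main}, we see that $\Phi_F^p$ converges uniformly as $p\to-\infty$. By Lemma \ref{lem:tree}(b), so does the height function when $\sum_k\omega_F(r_k)<\infty$. The estimates of Theorem \ref{thm:limit} do not depend on the cost. They therefore hold for the greedy matching, with these limits in place of $\Phi_F$ and $H_{\pi_F}$.
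\end{rem}

\begin{rem}[Open questions]
We have not computed the constants $\rho_p$. We do not know which even degrees occur in $\T^p$, or whether there are branch points of infinite degree besides the root. In the plane, one may ask whether the long edges of a concave random matching converge to a plan that transports white noise. Our comparison principle relies on the order of the line and does not address this question.
\end{rem}

\end{document}
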